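\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\N}{\mathcal{N}_1}
\newcommand{\UU}{\mathcal{U}_1}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Infinitesimal one-parameter subgroups in all characteristics]{Infinitesimal one-parameter subgroups of reductive groups in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of arbitrary characteristic $p>0$. We prove that every homomorphism from a finite subgroup scheme of $\Ga$ to $G$ has a canonical extension to $\Ga$. We deduce that the variety of height $r$ infinitesimal one-parameter subgroups of $G$ is always equivariantly homeomorphic to the variety of commuting $r$-tuples of $p$-unipotent elements of $G$. For each $r\ge 2$, it is homeomorphic to the variety of commuting $r$-tuples of $[p]$-nilpotent elements of $Lie(G)$ if and only if $p$ is not a torsion prime for $G$. This is also the exact condition for $G$ to have an exponential map in the sense of Sobaje.
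\end{abstract}

\maketitle

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$, with Lie algebra $\g$. Put $\N(\g)=\{X\in\g : X^{[p]}=0\}$ and $\UU(G)=\{u\in G: u^p=1\}$, and write $\CC_r(\N(\g))$ and $\CC_r(\UU(G))$ for the corresponding varieties of commuting $r$-tuples. Let $V_r(G)$ be the variety of homomorphisms from the Frobenius kernel $\mathbb{G}_{a(r)}$ to $G$. By work of Suslin, Friedlander, and Bendel \cite{SFB1}, \cite{SFB2}, it is homeomorphic to the cohomological variety of $G_{(r)}$.

Building on \cite{SFB1}, \cite{M}, and \cite{CLN}, Sobaje \cite{So1} showed that an \textit{exponential map} for $G$ gives a bijection from $\CC_r(\N(\g))$ to $V_r(G)$, and that such a map exists when $p$ is pretty good. He later proved that in separably good characteristic this map is the restriction of a Springer isomorphism \cite{So2}, \cite{So3}. These methods need $p$ to be good. At bad primes there is no Springer isomorphism, and centralizers of nilpotent elements need not be smooth. Apart from the classical matrix groups treated in \cite{SFB1}, we know of no comparable description of $V_r(G)$, $r\ge2$, at such primes.

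In this paper we describe $V_r(G)$ for every $G$, every $p$, and every $r$. We construct a canonical $G$-equivariant homeomorphism $\exp:\N(\g)\to\UU(G)$, and we prove (Theorem \ref{main}) that
$$(\exp X_0,\ldots,\exp X_{r-1})\longmapsto\Big(t\mapsto \exp(tX_0)\exp(t^pX_1)\cdots\exp(t^{p^{r-1}}X_{r-1})\Big)$$
is a $G$-equivariant homeomorphism from $\CC_r(\UU(G))$ to $V_r(G)$. Thus the cohomological variety of $G_{(r)}$ is always homeomorphic to $\Hom((\mathbb{Z}/p)^r,G)$. We then determine when commuting in the group can be replaced by commuting in the Lie algebra (Theorem \ref{torsion}). If $p$ is not a torsion prime for $G$, then $G$ has an exponential map and $\CC_r(\N(\g))\cong V_r(G)$ for all $r$. If $p$ is a torsion prime, then $G$ has no exponential map, and these two varieties are not even homeomorphic for any $r\ge2$.

Both results rest on an extension theorem (Theorem \ref{extension}): a homomorphism to $G$ from a subgroup scheme of $\Ga$ of order $q$ extends uniquely to a one-parameter subgroup of ``degree less than $q$.'' Its proof uses the Bruhat--Tits building, and involves no case analysis and no classification of orbits.

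Section 1 collects the facts that we quote, and Section 2 proves the extension theorem. The description of $V_r(G)$ is in Section 3, and torsion primes are treated in Section 4. In Section 5 we obtain a solution of Serre's saturation problem in all characteristics.

\section{Preliminaries and Notation}

Varieties are reduced and are identified with their $k$-points. This applies in particular to centralizers and to $\Hom(E,G)$ for a finite group scheme $E$; we make no claims about the non-reduced scheme structures. We fix a closed embedding $G\le GL_n$.

A \textit{one-parameter subgroup} is a homomorphism $\psi:\Ga\to G$. Its tangent vector $\dot\psi=d\psi(\frac{d}{dt})$ lies in $\N(\g)$, and tangent vectors identify $V_1(G)$ with $\N(\g)$. We put $\psi^{(i)}(t)=\psi(t^{p^i})$. If $\dot\psi=0$, then $\psi=\chi^{(1)}$ for a one-parameter subgroup $\chi$.

Let $T\le B$ be a maximal torus and a Borel subgroup, with roots $\Phi$, positive roots $\Phi^+$, and simple roots $\Pi$. Let $U$ be the unipotent radical of $B$, with Lie algebra $\fu$. Let $\pi:\widetilde G\to G$ be the simply connected cover of the derived group. It induces isomorphisms between unipotent radicals of Borel subgroups, which we use as identifications. The group $G$ acts on $\widetilde\g=Lie(\widetilde G)$. We choose root homomorphisms $x_\alpha$ so that $x_{\pm\alpha}$ come from the standard ones of $SL_2$, and we set $e_\alpha=\dot x_\alpha$ and $h_\alpha=[e_\alpha,e_{-\alpha}]$. In $\widetilde\g$ we have
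\begin{equation}\label{sl2}
\Ad(x_\alpha(c))e_{-\alpha}=e_{-\alpha}+ch_\alpha-c^2e_\alpha,\qquad h_\alpha\ne0,
\end{equation}
the inequality holding because each coroot belongs to a basis of the coroot lattice.

The prime $p$ is a \textit{torsion prime} for $G$ if it divides the order of the group scheme $\ker\pi$ or is a torsion prime for a component of $\Phi$ \cite{St2}. The latter are $2$ for $B_\ell$ $(\ell\ge3)$, $D_\ell$ $(\ell\ge4)$, and $G_2$; $2$ and $3$ for $F_4$, $E_6$, and $E_7$; and $2$, $3$, and $5$ for $E_8$.

We need four standard facts about loop groups. In stating them we take $G$ to be simple and simply connected. Let $K_0=k((s^{-1}))$, and let $\deg_s f$ be the largest exponent of $s$ in $f\in K_0$. Let $\mathcal{B}$ be the Bruhat--Tits building of $G(K_0)$, and let $\mathcal{A}=Y(T)\otimes\mathbb{R}$ be its standard apartment, where $Y(T)$ is the cocharacter group.

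\begin{enumerate}[(L1)]
\item The action of $G(K_0)$ preserves types, and the translates of $\mathcal{A}$ cover $\mathcal{B}$. The stabilizer $P_y$ of $y\in\mathcal{A}$ is generated by $T(k[[s^{-1}]])$ and the $x_\alpha(f)$ with $\deg_sf\le\langle\alpha,y\rangle$. There is a surjection $\rho_y$ from $P_y$ to a connected reductive $k$-group $M_y$. Its kernel is open, and contains the $x_\alpha(f)$ with $\deg_sf<\langle\alpha,y\rangle$ and the elements of $T(k[[s^{-1}]])$ with value $1$ at $s=\infty$. The alcoves having $y$ in their closure correspond equivariantly to the Borel subgroups of $M_y$. The fundamental alcove, given by $0<\langle\alpha,y\rangle<1$ for $\alpha\in\Phi^+$, has stabilizer
$$I=\{h\in G(k[[s^{-1}]]) : h(\infty)\in B\}.$$
See \cite[\S\S2--3]{T}.

\item A group of isometries of $\mathcal{B}$ with a bounded orbit has a fixed point \cite[\S3.2]{BT}. A subset of $G(K_0)$ whose matrix entries have bounded degree moves any given point within a bounded set.

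\item Every orbit of $\Gamma=G(k[s])$ on $\mathcal{B}$ meets the closed dominant chamber of $\mathcal{A}$ in exactly one point \cite[Theorem 1]{Sou}, \cite[Theorem 2.1]{Ma}.

\item For a $k$-algebra $R$, let $G^+(R)$ be the kernel of $G(R[[t^{-1}]])\to G(R)$. An element of $G(R((t^{-1})))$ has at most one factorization $w_-w_+$ with $w_-\in G(R[t])$ and $w_+\in G^+(R)$. If $w\in G(k[z]((t^{-1})))$ equals $1$ at $z=0$, then it has such a factorization over $R=k[z,1/d]$, for some $d\in k[z]$ with $d(0)\ne0$. This is the openness of the big cell \cite[\S2.3]{Z}.
\end{enumerate}

We also use the theorem of Borel and Tits that a unipotent subgroup of a connected reductive group lies in a Borel subgroup \cite[\S30.4]{Hu}.

\section{Extending Homomorphisms to the Additive Group}

Let $E$ be a finite subgroup scheme of $\Ga$ of order $q$. It is the kernel of a monic additive polynomial $s=s(t)$ of degree $q$, and $k[E]=k[t]/(s)$. The main examples are $\mathbb{G}_{a(r)}$, where $s=t^{p^r}$, and $\mathbb{F}_q$, where $s=t^q-t$.

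\begin{defn}\label{degree}
Let $\D_q(B)$ be the set of one-parameter subgroups $\psi$ of $U$ such that all matrix entries of $\psi(t)$ on $\widetilde\g/\fu$ have degree less than $q$ in $t$. Let $\D_q(G)$ be the union of these sets over all Borel subgroups of $G$. We say that its elements have \textit{degree less than $q$}.
\end{defn}

The set $\D_q(G)$ is stable under automorphisms of $G$ and under the substitutions $t\mapsto ct$. Composition with $\pi$ identifies $\D_q(\widetilde G)$ with $\D_q(G)$.

\begin{thm}\label{extension}
Let $G$ be any connected reductive group over $k$. Every homomorphism $E\to G$ extends uniquely to a one-parameter subgroup of degree less than $q$. Moreover, $\D_q(G)$ is naturally an affine variety, and restriction $\D_q(G)\to\Hom(E,G)$ is a finite bijective morphism, hence a homeomorphism.
\end{thm}

We begin with uniqueness.

\begin{lemma}\label{faithful}
Let $B'$ be a second Borel subgroup, with unipotent radical $U'$ and $\fu'=Lie(U')$.
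\begin{enumerate}
\item The stabilizer in $U$ of $\fu+\fu'\subseteq\widetilde\g$ is $U\cap U'$.
\item The representation of $U\cap U'$ on $\widetilde\g/(\fu+\fu')$ is a closed embedding.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $T\le B\cap B'$. A closed $T$-stable subgroup of $U$ is generated by the root subgroups it contains \cite[\S28.1]{Hu}. If $\alpha$ is positive for $B$ and negative for $B'$, then $e_{-\alpha}\in\fu'$, and (\ref{sl2}) shows that $x_\alpha(1)$ moves it out of $\fu+\fu'$. This proves (1). If $\alpha$ is positive for both, then $x_\alpha(1)$ and $e_\alpha$ act nontrivially on the class of $e_{-\alpha}$. The kernels of the representation in (2) and of its differential are $T$-stable, so both are trivial.
\end{proof}

\begin{prop}\label{unique}
Two elements of $\D_q(G)$ which agree on $E$ are equal.
\end{prop}

\begin{proof}
Let $\psi\in\D_q(B)$ and $\psi'\in\D_q(B')$ agree on $E$. Their common restriction stabilizes $\fu$ and $\fu'$. Hence the matrix entries of $\psi(t)$ from $(\fu+\fu')/\fu$ to $\widetilde\g/(\fu+\fu')$ are divisible by $s$. They have degree less than $q$, so they vanish. By Lemma \ref{faithful}(1) the image of $\psi$ lies in $U\cap U'$, and by symmetry so does that of $\psi'$. The matrices of $\psi(t)$ and $\psi'(t)$ on $\widetilde\g/(\fu+\fu')$ have degree less than $q$ and are congruent modulo $s$, so they coincide. Now apply Lemma \ref{faithful}(2).
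\end{proof}

For existence, fix $\phi:E\to G$, and let $a\in k[E]$ denote the coordinate on $E$. We first solve a weaker problem.

\begin{lemma}\label{coboundary}
There is $g\in G(k[t])$ such that
\begin{equation}\label{cob}
g(t+a)=\phi(a)g(t)\quad\text{in } G(k[E][t]).
\end{equation}
Furthermore, $\phi$ factors through the unipotent radical of a Borel subgroup.
\end{lemma}

\begin{proof}
The morphism $s:\mathbb{A}^1\to\mathbb{A}^1$ is an $E$-torsor. The action $a\cdot(t,h)=(t+a,\phi(a)h)$ descends the trivial right $G$-torsor $\mathbb{A}^1\times G$ to a $G$-torsor on the $s$-line. By Steinberg's theorem (\cite[Theorem 1.9]{St1}, \cite[8.6]{BS}), this torsor is trivial over $k(s)$. It therefore has a reduction to $B$ over $k(s)$, and the reduction extends over $\mathbb{A}^1$ because $G/B$ is complete. All $B$-torsors on $\mathbb{A}^1$ are trivial, so our torsor has a section. Its pullback to the $t$-line is the required $g$.

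The $E$-equivariant morphism $t\mapsto g(t)B$ extends to $\mathbb{P}^1\to G/B$. The extension is equivariant, since $E\times\mathbb{A}^1$ is schematically dense in $E\times\mathbb{P}^1$. As $E$ fixes $\infty$, it fixes a point of $G/B$. Finally, $E$ has no nontrivial homomorphism to a torus.
\end{proof}

In particular $\phi$ lifts to $\widetilde G$. Working with one factor at a time, we may assume in the proof of existence that $G$ is simple and simply connected.

Let $K=k((t^{-1}))\supseteq K_0=k((s^{-1}))$, and write $G^+=G^+(k)$. We have $K=k[t]\otimes_{k[s]}K_0$. Hence an element $h$ of $G(K)$ lies in $G(K_0)$ exactly when $h(t+a)=h(t)$, and likewise for $G(k[t])$ and $\Gamma=G(k[s])$. We are free to replace a solution $g$ of (\ref{cob}) by $g\gamma$ with $\gamma\in\Gamma$, and the building will tell us which $\gamma$ to take. (Facts (L2) and (L3) are combined in a similar way, for other purposes, in \cite{ARR}.)

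For $c\in k$, let $\tau_c$ be the automorphism $t\mapsto t+c$ of $K$. It acts on $K_0$ by $s\mapsto s+s(c)$, and so preserves degrees and leading coefficients there. Thus $G(K_0)\rtimes k$ acts on $\mathcal{B}$ by type-preserving isometries, with each $\tau_c$ fixing $\mathcal{A}$ pointwise. Checking on generators gives $\rho_y\circ\tau_c=\rho_y$ for $y\in\mathcal{A}$. So $\rho_y$ extends to the stabilizer $P_y\rtimes k$ by $\rho_y(\tau_c)=1$, and this stabilizer acts through $\rho_y$ on the alcoves around $y$.

Inside $G(K)\rtimes k$, define
$$\Sigma=(G(K_0)\rtimes k)\cap g^{-1}(G^+\rtimes k)g,\qquad \Sigma_0=G(K_0)\cap g^{-1}G^+g.$$
By (\ref{cob}), the element $h_c=g(t)^{-1}g(t+c)$ is unchanged by $t\mapsto t+a$. Therefore
\begin{equation}\label{hc}
h_c\in\Gamma\quad\text{and}\quad h_c\tau_c=g^{-1}\tau_cg\in\Sigma\qquad(c\in k).
\end{equation}

\begin{lemma}\label{alcove}
For every $\sigma\in\Sigma$, the powers $\sigma^{p^m}$, $m\ge1$, lie in $G(K_0)$ and tend to $1$. The group $\Sigma$ fixes an alcove of $\mathcal{B}$ pointwise.
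\end{lemma}

\begin{proof}
Since $\Sigma/\Sigma_0$ embeds in $k$, we have $\sigma^p\in\Sigma_0$. An element of $G^+$ is a matrix $1+N$ in which $N$ has entries of negative degree, and $(1+N)^{p^m}=1+N^{p^m}$ tends to $1$. This gives the first claim.

Each element of $\Sigma$ has the form $g(t)^{-1}w\,g(t+c)\,\tau_c$ with $w\in G^+$. The entries of $g(t)^{-1}w\,g(t+c)$ have degree bounded independently of $w$ and $c$, and $\tau_c$ fixes the origin of $\mathcal{A}$. By (L2), $\Sigma$ has a fixed point. A $G(K_0)$-conjugate $\Sigma'$ of $\Sigma$ thus fixes some $y\in\mathcal{A}$. The kernel of $\rho_y$ on $P_y$ is open, so by the first claim every element of $\rho_y(\Sigma')$ has $p$-power order. Hence $\rho_y(\Sigma')$ lies in a Borel subgroup of $M_y$, and $\Sigma'$ stabilizes the corresponding alcove. It fixes this alcove pointwise because it preserves types.
\end{proof}

The next lemma shows that $\Sigma_0$ is large. This will force the alcove to lie in the $\Gamma$-orbit of the fundamental one.

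\begin{lemma}\label{large}
Let $\alpha\in\Phi^+$, put $w=g\,x_{-\alpha}(z/s)\,g^{-1}$, and write $w=w_-w_+$ over $k[z,1/d]$ as in \textup{(L4)}. For $b\in k$ with $d(b)\ne0$, let $\gamma_b$ and $\sigma_b$ be the values of $g^{-1}w_-g$ and $g^{-1}w_+g$ at $z=b$. Then
$$x_{-\alpha}(b/s)=\gamma_b\sigma_b,\qquad \gamma_b\in\Gamma,\quad\sigma_b\in\Sigma_0.$$
\end{lemma}

\begin{proof}
Specialize to $z=b$. By (\ref{cob}) we have $w(t+a)=\phi(a)w(t)\phi(a)^{-1}$, so
$$w_-(t+a)\cdot w_+(t+a)=\big(\phi(a)w_-(t)\phi(a)^{-1}\big)\cdot\big(\phi(a)w_+(t)\phi(a)^{-1}\big).$$
Uniqueness of the factorization over $k[E]$ gives $w_\pm(t+a)=\phi(a)w_\pm(t)\phi(a)^{-1}$. Thus $\gamma_b\in G(k[t])$ and $\sigma_b\in g^{-1}G^+g$ are both unchanged by $t\mapsto t+a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
Replacing $g$ by $g\gamma$ replaces $\Sigma$ by $\gamma^{-1}\Sigma\gamma$. By Lemma \ref{alcove} and (L3), we may therefore assume that $\Sigma$ fixes pointwise an alcove $C$ in the dominant chamber of $\mathcal{A}$.

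We claim that $C$ is the fundamental alcove. If not, there are $y\in C$ and $\alpha\in\Phi^+$ with $\langle\alpha,y\rangle>1$. By Lemma \ref{large}, there is $b\ne0$ with $x_{-\alpha}(b/s)\,y\in\Gamma y$. A calculation in $SL_2$ gives
$$x_{-\alpha}(b/s)=x_\alpha(s/b)\,n\,x_\alpha(s/b),$$
where $n$ normalizes $T$ and acts on $\mathcal{A}$ as the reflection in the wall $\langle\alpha,\cdot\rangle=1$. The element $x_\alpha(s/b)$ lies in $\Gamma$ and fixes $y$, so $ny\in\Gamma y$. The wall separates $y$ from the origin, so $ny$ is strictly closer to the origin than $y$ is. The dominant Weyl conjugate of $ny$ is then a second dominant point of $\Gamma y$. This contradicts (L3), and the claim follows.

We now have $\Sigma_0\le I$, and (\ref{hc}) gives $h_c\in\Gamma\cap I=B(k)$ for all $c$. Replace $g$ by $g(0)^{-1}g$ and $\phi$ by its conjugate $g(0)^{-1}\phi\,g(0)$. This preserves (\ref{cob}), $\Sigma$, and the $h_c$, and it makes $g(0)=1$. Setting $t=0$ in $g(t+c)=g(t)h_c$ gives $h_c=g(c)$. Therefore $g$ is a one-parameter subgroup of $B$, hence of $U$. Setting $t=0$ in (\ref{cob}) shows that it extends $\phi$.

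Next we bound its degree. Apply Lemma \ref{large} to this $g$ and any $\alpha\in\Phi^+$. We have $\sigma_b\in I$, and $\sigma_b(\infty)\in U$ by the first claim of Lemma \ref{alcove}. Also $x_{-\alpha}(b/s)$ lies in $I$ and has value $1$ at $\infty$. So $\gamma_b\in\Gamma\cap I$ is constant, and it equals $\sigma_b(\infty)^{-1}\in U$. This holds whenever $d(b)\ne0$, and $g\in U(k[t])$, so $w_-\in U(k[z,1/d][t])$. Both $w_-$ and $w_+$ equal $1$ at $z=0$, by uniqueness. Differentiating $w=w_-w_+$ there gives
$$s^{-1}\Ad(g(t))e_{-\alpha}\in\fu[t]+t^{-1}\g[[t^{-1}]].$$
Hence $\Ad(g(t))e_{-\alpha}$ has degree less than $q$ modulo $\fu$. Since $U$ acts trivially on $Lie(B)/\fu$, we conclude that $g\in\D_q(B)$. With Proposition \ref{unique}, this shows that restriction is bijective.

It remains to prove finiteness, and here $G$ is again arbitrary. By Lemma \ref{faithful}(2) with $B'=B$, the matrix entries on $\widetilde\g/\fu$ generate $k[U]$. So there is $m$ such that $\D_q(B)$ is a closed $B$-stable subset of the affine $G$-variety $Z$ of one-parameter subgroups whose entries in $GL_n$ have degree at most $m$. The ring $k[\D_q(B)]$ is generated by the coefficients of the entries of $\psi(t)$ on $\widetilde\g/\fu$. These entries equal their remainders modulo $s$, so their coefficients are regular functions of $\psi|_E$. Thus $\D_q(B)\to\Hom(E,G)$ is a closed embedding.

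As $G/B$ is complete, the maps from $G\times^B\D_q(B)$ to $Z$ and to $\Hom(E,G)$ are proper. The image of the first is $\D_q(G)$, which is therefore closed in $Z$. The second factors through the surjection onto $\D_q(G)$, so restriction is proper. A proper morphism of affine varieties is finite.
\end{proof}

\section{Exponentiation and Infinitesimal One-parameter Subgroups}

We apply Theorem \ref{extension} to the subgroup schemes $\mathbb{G}_{a(1)}$ and $\mathbb{F}_p$, both of order $p$. This gives finite bijective $G$-equivariant morphisms
\begin{equation}\label{roof}
\N(\g)\longleftarrow\D_p(G)\longrightarrow\UU(G),
\end{equation}
sending $\psi$ to $\dot\psi$ and to $\psi(1)$. For $X\in\N(\g)$, let $\exp_X$ be the element of $\D_p(G)$ with tangent vector $X$, and put $\exp(X)=\exp_X(1)$.

\begin{prop}\label{exp}
The map $\exp:\N(\g)\to\UU(G)$ is a homeomorphism which commutes with $\pi$ and with all automorphisms of $G$. It has the following properties.
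\begin{enumerate}
\item $\exp_X(c)=\exp(cX)$ for all $c\in k$.
\item The centralizers in $G$ of $X$, of $\exp(X)$, and of $\exp_X(\Ga)$ coincide.
\item If $\exp(X)$ and $\exp(Y)$ commute, then $\exp_X(\Ga)$ and $\exp_Y(\Ga)$ commute, and $[X,Y]=0$.
\item If $p$ is good for $G$, then $\exp$ is the map of \cite[Theorem 3.4]{So1}.
\end{enumerate}
\end{prop}

\begin{proof}
The first sentence, (1), and (2) follow from (\ref{roof}) and the remarks after Definition \ref{degree}. In (3), part (2) shows that each $\exp_Y(c)$ commutes with $\exp(X)$, and then that it commutes with $\exp_X(\Ga)$. Differentiating gives $[X,Y]=0$.

For (4), let $\psi$ be the one-parameter subgroup attached to $X\ne0$ in \cite{So1}. By \cite[Proposition 4.3]{So1} it lies in a good $A_1$ in the sense of \cite{Sei}. So there is a cocharacter $\lambda$, with weights at most $2p-2$ on $\g$, such that $\lambda(c)\psi(t)\lambda(c)^{-1}=\psi(c^2t)$. Choose $T\le B$ so that $\lambda$ is a dominant cocharacter of $T$. Then $\psi(\Ga)\le U$, and the weights on $\widetilde\g/\fu$ lie between $2-2p$ and $0$. The coefficient of $t^j$ in $\Ad(\psi(t))$ raises weights by $2j$, so it vanishes on $\widetilde\g/\fu$ for $j\ge p$. Thus $\psi\in\D_p(G)$, and $\psi=\exp_X$.
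\end{proof}

\begin{thm}\label{main}
Let $G$ be a connected reductive group in any characteristic $p>0$, and let $r\ge1$. Then
$$(\exp X_0,\ldots,\exp X_{r-1})\longmapsto\exp_{X_0}\exp_{X_1}^{(1)}\cdots\exp_{X_{r-1}}^{(r-1)}\big|_{\mathbb{G}_{a(r)}}$$
is a $G$-equivariant homeomorphism $\CC_r(\UU(G))\to V_r(G)$.
\end{thm}

\begin{proof}
Let $\CC\subseteq\D_p(G)^r$ be the closed subvariety of tuples with pairwise commuting images. By (\ref{roof}) and Proposition \ref{exp}(3), evaluation at $1$ is a finite bijective morphism $\CC\to\CC_r(\UU(G))$. It suffices to prove that the morphism
$$\mu:\CC\to V_r(G),\qquad(\psi_0,\ldots,\psi_{r-1})\mapsto\psi_0\psi_1^{(1)}\cdots\psi_{r-1}^{(r-1)}\big|_{\mathbb{G}_{a(r)}}$$
is also finite and bijective.

Injectivity follows by McNinch's argument \cite[Theorem 9.6]{M}, as in \cite{So1}. The product has tangent vector $\dot\psi_0$, which determines $\psi_0$. After cancelling $\psi_0$, what remains determines $\psi_1\cdots\psi_{r-1}^{(r-2)}$ on $\mathbb{G}_{a(r-1)}$, and we use induction on $r$.

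For surjectivity, let $\phi\in V_r(G)$. By Theorem \ref{extension} it extends to a one-parameter subgroup $\psi$. Starting from $\chi_0=\psi$, we construct $\psi_0,\ldots,\psi_{i-1}\in\D_p(G)$ and a one-parameter subgroup $\chi_i$, all with pairwise commuting images, such that
\begin{equation}\label{expansion}
\psi=\psi_0\psi_1^{(1)}\cdots\psi_{i-1}^{(i-1)}\chi_i^{(i)}.
\end{equation}
Given these, put $X_i=\dot\chi_i$ and $\psi_i=\exp_{X_i}$. The images of $\psi_0,\ldots,\psi_{i-1},\chi_i$ centralize $\chi_i$ and so fix $X_i$. By Proposition \ref{exp}(2) they centralize $\psi_i$. Thus $t\mapsto\psi_i(-t)\chi_i(t)$ is a one-parameter subgroup with zero tangent vector. Writing it as $\chi_{i+1}^{(1)}$ completes the inductive step. Since $\chi_r^{(r)}$ is trivial on $\mathbb{G}_{a(r)}$, we obtain $\phi=\mu(\psi_0,\ldots,\psi_{r-1})$.

Finally, let $c\in k^\times$ act on $V_r(G)$ by $\phi(t)\mapsto\phi(ct)$, and on $\CC$ by $\psi_i(t)\mapsto\psi_i(c^{p^i}t)$. Both coordinate rings are generated in positive degrees for the resulting gradings, and $\mu$ is equivariant. By injectivity, only the trivial tuple maps to the trivial homomorphism. The graded form of Nakayama's lemma now shows that $\mu$ is finite.
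\end{proof}

Combining this with \cite[Theorem 5.2]{SFB2} gives the following.

\begin{cor}
For all $G$, $p$, and $r$, the cohomological variety of $G_{(r)}$ is homeomorphic to $\Hom((\mathbb{Z}/p)^r,G)$.
\end{cor}

We also obtain a description of all one-parameter subgroups, of the kind used by Friedlander \cite{F} to define support varieties of rational modules.

\begin{cor}
Every one-parameter subgroup of $G$ has the form $\prod_{i\ge0}\exp_{X_i}^{(i)}$ for a unique sequence $X_i\in\N(\g)$ which is eventually zero and has pairwise commuting exponentials.
\end{cor}

\begin{proof}
Uniqueness follows from Theorem \ref{main}. Given $\psi$, take the sequence $X_i$ constructed in (\ref{expansion}). We may assume that $\psi(\Ga)\le U$. If $\nu$ is a large multiple of a strictly dominant cocharacter, then $\nu(c)\psi(t/c)\nu(c)^{-1}$ has a limit as $c\to0$. Since $\mu$ is finite for every $r$, each $c^{-p^i}\Ad(\nu(c))X_i$ also has a limit. So $X_i=0$ once $p^i$ exceeds all weights of $\nu$ on $\g$. The resulting finite product agrees with $\psi$ on every Frobenius kernel, and hence equals $\psi$.
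\end{proof}

\begin{remark}
One cannot replace ``homeomorphism'' by ``isomorphism'' in Theorem \ref{main}, even for $r=1$. If $G=PGL_2$ and $p=2$, then $\N(\g)\cong\mathbb{A}^2$, while $\UU(G)$ is the complement of a conic in $\mathbb{P}^2$ and has Picard group $\mathbb{Z}/2$ \cite[Example 1.4]{C}.
\end{remark}

\section{Exponential Maps and Torsion Primes}

According to \cite[Definition 2.3]{So1}, an \textit{exponential map} for $G$ is an injective equivariant map $\mathcal{E}:\N(\g)\to G$ with two properties. First, $\mathcal{E}_X:t\mapsto\mathcal{E}(tX)$ is a one-parameter subgroup with tangent vector $X$. Second, $\mathcal{E}_X(\Ga)$ acts trivially on the centralizer $C_\g(X)$.

\begin{thm}\label{torsion}
For a connected reductive group $G$, the following are equivalent.
\begin{enumerate}[(a)]
\item $p$ is not a torsion prime for $G$.
\item $G$ has an exponential map.
\item $\exp(X)$ and $\exp(Y)$ commute for all $X,Y\in\N(\g)$ with $[X,Y]=0$.
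\item For every $r\ge1$, the $G$-varieties $\CC_r(\N(\g))$ and $V_r(G)$ are isomorphic.
\item For some $r\ge2$, the spaces $\CC_r(\N(\g))$ and $V_r(G)$ are homeomorphic.
\end{enumerate}
\end{thm}

We first reduce the non-torsion case to the results of \cite{So1} and \cite{So2}.

\begin{prop}\label{nontorsion}
If $p$ is not a torsion prime for $G$, then $G$ has an exponential map which is a morphism of varieties.
\end{prop}

\begin{proof}
The only simple factors of $\widetilde G$ for which $p$ can be bad are $Sp_{2\ell}$ with $p=2$ and $G_2$ with $p=3$. These are the fixed point groups of graph automorphisms of $SL_{2\ell}$ and $Spin_8$, for which the same primes are good. Replacing such factors, we obtain a simply connected group $\widetilde H$ for which $p$ is good, and an automorphism $\sigma$ of $\widetilde H$ with fixed point group $\widetilde G$. The scheme-theoretic centers satisfy $Z(\widetilde G)\le Z(\widetilde H)$.

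Write $G=(\widetilde G\times S)/Q$, with $S$ a torus and $Q$ a finite central subgroup scheme. Put $H_1=(\widetilde H\times S)/Q$, let $T_1$ be a maximal torus of $H_1$, and put $H=(H_1\times T_1)/Z(H_1)$, with the center embedded antidiagonally. Then $G\le H$, the center of $H$ is a torus, and $\widetilde H\to H$ has kernel $\ker\pi$, whose order is prime to $p$. So in the root datum of $H$, the quotients by the root lattice and by the coroot lattice have no $p$-torsion. As $p$ is good, it is pretty good for $H$ (see \cite[Lemma 2.10 and Definition 2.11]{He}).

By Proposition \ref{exp}(4) and \cite[Theorem 3.5]{So1}, $\exp$ is an exponential map for $H$. On each simple factor of $\widetilde H$ it is the restriction of a Springer isomorphism \cite[Theorem 4.1]{So2}. The map $\widetilde H\to H$ has injective differential, so it identifies the restricted nullcones as varieties, and $\exp$ is a morphism for $H$. Since $\exp$ commutes with $\sigma$, it takes $\N(\widetilde\g)$ into $\widetilde G$, and hence takes $\N(\g)$ into $G$. This restriction is the required map, because $C_\g(X)\subseteq C_{Lie(H)}(X)$.
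\end{proof}

Levy, McNinch, and Testerman \cite{LMT} showed that at every torsion prime $\g$ has nil subalgebras which lie in no Borel subalgebra. The pairs used below are in the spirit of their examples.

\begin{prop}\label{pairs}
If $p$ is a torsion prime for $G$, then there are $X,Y\in\N(\g)$ such that $[X,Y]=0$ but $\exp(X)$ and $\exp(Y)$ do not commute.
\end{prop}

\begin{proof}
Two one-parameter subgroups of $\widetilde G$ whose images commute in $G$ already commute in $\widetilde G$, since their commutator is a morphism from $\mathbb{A}^2$ to the finite scheme $\ker\pi$. By Proposition \ref{exp}(3), it therefore suffices to find $X,Y\in\N(\widetilde\g)$ such that $d\pi([X,Y])=0$ and $\exp_X(\Ga)$ does not fix $Y$.

Suppose first that $p$ is not a torsion prime for $\Phi$. Then $\ker d\pi$ contains a nonzero element $W$ of $Lie(Z(\widetilde G))$. The factors in which $W$ has a nonzero component are of the form $SL_m$ with $p\mid m$, or $Sp_m$ with $p=2$, and the component is a scalar matrix $c$. In each such factor, take the operators $\frac{d}{dx}$ and $cx$ on a direct sum of $m/p$ copies of $k[x]/(x^p)$. In the symplectic case these lie in a diagonally embedded $\mathfrak{sl}_2$. Their $p$-th powers vanish and their commutator is $c$. We obtain $X,Y\in\N(\widetilde\g)$ with $[X,Y]=W\ne0$, as required.

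Now suppose that $p$ is a torsion prime for $\Phi$. We may assume that $G=\widetilde G$. The Dynkin diagram has a subdiagram $\Delta\subseteq\Pi$ of one of the types listed for $p$ in the following table, which uses Bourbaki's numbering of $\Delta$. Choose $\alpha\in\Delta$ as indicated, put $J=\Delta\setminus\{\alpha\}$, and let $\lambda$ be the sum of the positive coroots of the subsystem spanned by $J$. The table gives the coefficients of $\lambda$ on the simple coroots of $\Delta$, and expresses the highest root $\theta$ of $\Delta$ as a fundamental weight of $\Delta$.
$$\begin{array}{c|c|c|c|c}
p&\Delta&\alpha&\lambda&\theta\\ \hline
2&G_2&\alpha_2&(1,0)&\omega_2\\
2&B_3&\alpha_2&(1,0,1)&\omega_2\\
2&D_4&\alpha_2&(1,0,1,1)&\omega_2\\
3&F_4&\alpha_2&(1,0,2,2)&\omega_1\\
3&E_6&\alpha_4&(2,1,2,0,2,2)&\omega_2\\
5&E_8&\alpha_5&(4,4,6,6,0,3,4,3)&\omega_8
\end{array}$$
In every row $\alpha$ has coefficient $p$ in $\theta$, and
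$$\langle\alpha,\lambda\rangle=-(2p-1),\qquad\langle\theta,\lambda\rangle=p-2.$$
The Levi subgroup $L$ defined by $J$ has derived group a product of groups $SL_m$ with $m\le p$. Symmetric powers give a homomorphism $SL_2\to L$ which restricts to $\lambda$ on the diagonal torus. Let $\psi$ be its restriction to the upper unitriangular group, and put $X=\dot\psi$.

We claim that $\exp_X=\psi$; the argument is that of \cite[Proposition 4.3]{So1}. The center of $L$ and the image of $\psi$ fix $X$. So by Proposition \ref{exp}(2), $\exp_X$ takes values in $L$ and commutes with $\psi$. Conjugation by $\lambda(c)$ acts on both one-parameter subgroups by $t\mapsto c^2t$. If they differed, their quotient would be $\chi^{(i)}$ with $i\ge1$ and $\dot\chi\ne0$, and $\dot\chi\in Lie(L)$ would have weight $2p^i$. But the weights on $Lie(L)$ are at most $2p-2$. This proves the claim.

Write $\Ad(\psi(t))=\sum_jt^jD_j$, so that $D_iD_j=\binom{i+j}{i}D_{i+j}$, and put $Y=D_{p-1}e_\alpha$. The vector $e_\alpha$ has weight $-(2p-1)$ and is fixed by the lower unitriangular subgroup of $SL_2$. It therefore generates a nonzero quotient of the Weyl module of highest weight $2p-1$, and $D_{2p-1}e_\alpha\ne0$. Hence
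$$[X,Y]=pD_pe_\alpha=0,\qquad D_pY=\binom{2p-1}{p}D_{2p-1}e_\alpha\ne0.$$
Thus $Y$ commutes with $X$ and is not fixed by $\exp_X(\Ga)$.

It remains to see that $Y^{[p]}=0$. Grade the Levi subalgebra defined by $\Delta$ by the coefficient of $\alpha$. Then $Y$ has degree $1$ and $\lambda$-weight $-1$, so $Y^{[p]}$ has degree $p$ and $\lambda$-weight $-p$. The degree $p$ part is an $SL_2$-module whose largest weight is $\langle\theta,\lambda\rangle=p-2$. So it has no nonzero vector of weight $-p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
Assume (a), and let $\mathcal{E}$ be as in Proposition \ref{nontorsion}. Then (b) holds. By \cite[Theorem 2.5]{So1}, the equivariant morphism
$$(X_0,\ldots,X_{r-1})\mapsto\mathcal{E}_{X_0}\cdots\mathcal{E}_{X_{r-1}}^{(r-1)}\big|_{\mathbb{G}_{a(r)}}$$
from $\CC_r(\N(\g))$ to $V_r(G)$ is bijective. If $\phi$ is the image of $(X_0,\ldots,X_{r-1})$, then $X_i$ is the coefficient of $t^{p^i}$ in the matrix $\big(\mathcal{E}_{X_0}\cdots\mathcal{E}_{X_{i-1}}^{(i-1)}\big)(t)^{-1}\phi(t)$. By induction on $i$, each $X_i$ is a regular function of $\phi$. This gives (d), and (d) implies (e).

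Assume (b), and let $X,Y\in\N(\g)$ commute. Then $\mathcal{E}_Y(\Ga)$ fixes $X$, so it centralizes $\exp(X)$. Hence $\exp(X)$ fixes the tangent vector $Y$ of $\mathcal{E}_Y$, and so commutes with $\exp(Y)$. This gives (c).

Suppose that (c) fails, and let $r\ge2$. By Proposition \ref{exp}, the tuples with commuting exponentials form a proper closed subset of $\CC_r(\N(\g))$. By Theorem \ref{main}, this subset is homeomorphic to $V_r(G)$. A Noetherian space cannot be homeomorphic to a proper closed subset of itself, since iterating the homeomorphism would produce an infinite strictly descending chain of closed sets. So (e) fails. Thus (e) implies (c).

Finally, (c) implies (a) by Proposition \ref{pairs}.
\end{proof}

\section{Saturation}

Serre's saturation problem \cite{Ser} asks for a canonical one-parameter subgroup through each element of order $p$. Seitz \cite{Sei} solved it in good characteristic by means of good $A_1$ subgroups. That approach is not always available at bad primes: when $p=3$, the group $G_2$ has elements of order $3$ which lie in no subgroup of type $A_1$ \cite{PST}. Theorem \ref{extension} gives a solution for every prime, and it applies equally to elementary abelian subgroups.

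\begin{thm}
Let $G$ be a connected reductive group in any characteristic $p>0$.
\begin{enumerate}
\item For each $u\in G$ of order $p$, there is a unique one-parameter subgroup $\phi_u$ of degree less than $p$ with $\phi_u(1)=u$. It is a closed embedding into the center of $C_G(u)$, and $u\mapsto\phi_u$ commutes with automorphisms of $G$. When $p$ is good, $\phi_u$ is the monomorphism defined by Seitz.
\item Every nontrivial finite elementary abelian $p$-subgroup $A\le G$ lies in a closed subgroup isomorphic to $\Ga$ which has the same centralizer as $A$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By (\ref{roof}), the unique choice is $\phi_u=\exp_X$ with $X=\exp^{-1}(u)\ne0$. It has nonzero differential, and it is injective because $\phi_u(c)=\exp(cX)$. The other assertions follow from Proposition \ref{exp} and \cite[Proposition 4.3]{So1}.

(2) Let $q=|A|$, and choose an isomorphism from the additive group of $\mathbb{F}_q$ to $A$. By Theorem \ref{extension}, it extends to a unique $\psi\in\D_q(G)$. Uniqueness implies that $C_G(A)$ centralizes $\psi$. The image of $\psi$ is a one-dimensional connected unipotent group containing $A$, and it has the required properties.
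\end{proof}

\end{document}
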